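# Integral Canonical Models of Shimura Varieties of Abelian Type in Ramified Mixed Characteristic

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** To a Shimura variety of abelian type with hyperspecial level at an arbitrary prime $p$ we attach an explicit invariant $q\in\{p,p^2,\ldots,\infty\}$. We prove that an integral canonical model over a $p$-adic ring of integers of ramification index $e$ exists if and only if $e<q$. We also prove that Milne's conjecture in its original form, in which all regular flat schemes are test schemes, holds for this Shimura variety if and only if $q=\infty$.

## 1. Introduction

Fix a prime $p$; the case $p=2$ is allowed. An integral canonical model is a smooth model with an extension property. The existence theorem of [Va3] is stated over an unramified base and for a restricted class of regular test schemes. We determine, for each Shimura variety of abelian type, how ramified the base can be and when the restriction on the test schemes can be removed.

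**1.1. The unramified case.** Let $(G,\mathcal X,H)$ be a Shimura triple of abelian type; thus $H\subset G(\mathbb Q_p)$ is hyperspecial. Let $v$ be a prime of the reflex field $E(G,\mathcal X)$ above $p$, and let $O$ be its local ring. The letter $K$ denotes a sufficiently small compact open subgroup of $G(\mathbb A_f^{(p)})$. By [Va3, Thm. 1.6 and Subsect. 4.1], $\mathrm{Sh}(G,\mathcal X)/H$ has an integral model $\mathcal N$ over $O$ with the following properties.

**(i)** It is a pro-étale cover of the smooth quasi-projective $O$-scheme $\mathcal N_K:=\mathcal N/K$. The latter is projective if $G^{\rm ad}$ has $\mathbb Q$-rank $0$.

**(ii)** If $Y$ is a healthy regular $O$-scheme, every $O$-morphism $Y_{\mathbb Q}\to\mathcal N$ extends to $Y$.

**(iii)** It is a pro-étale cover of an open closed subscheme of the model $\mathcal N^{\rm ad}$ of the adjoint triple, and $\mathcal N^{\rm ad}$ is the product of the models of the simple factors. Injective maps of triples induce finite morphisms at finite level.

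Here *healthy* means that abelian schemes extend across closed subsets of the special fibre that have codimension at least $2$ in $Y$. Discrete valuation rings of mixed characteristic are healthy, and so are smooth $O$-schemes [VZ, Cor. 5].

**1.2. The invariant $q$.** Fix an embedding $\overline{\mathbb Q}\hookrightarrow\overline{\mathbb Q}_p$ that induces $v$. Let $I$ be the set of simple factors of $G^{\rm ad}_{\overline{\mathbb Q}}$, equivalently of $G^{\rm ad}_{\mathbb R}$. Let $r_i$ be the real rank of the factor $i$. As $G_{\mathbb Q_p}$ is unramified, the Frobenius automorphism $\sigma$ permutes $I$. For an orbit $\mathfrak o$ put $r(\mathfrak o):=\sum_{i\in\mathfrak o}r_i$. If $r(\mathfrak o)>0$, put
$$n(\mathfrak o):=\min\{n\ge 1\mid r_i>0\text{ and }r_{\sigma^ni}>0\text{ for some }i\in\mathfrak o\}.$$
We define
$$q=q(G,\mathcal X,v):=\min\{p^{n(\mathfrak o)}\mid r(\mathfrak o)\ge2\},\qquad \min\emptyset:=\infty .$$
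Thus $q=\infty$ exactly when each simple factor of $G^{\rm ad}_{\mathbb Q_p}$ contributes either a complex ball or a point to a connected component of $\mathcal X$.

**1.2.1. Examples.** For Siegel modular varieties of genus at least $2$ we have $q=p$. For ball quotients we have $q=\infty$. For Hilbert modular varieties, $q=\infty$ if $p$ splits completely and $q=p$ otherwise. For a quadratic space over a totally real field, of signature $(m,2)$ with $m\geq3$ at one real place and definite at the others, $q$ is the cardinality of the residue field of $v$.

**1.3. Definitions. (a)** A regular local ring of mixed characteristic $(0,p)$ and dimension $d\ge2$ is *$q$-moderate* if it has a regular system of parameters $x_1,\ldots,x_d$ such that
$$p\notin\bigl(x_1^q,\ldots,x_d^q,\ (x_1\cdots x_d)^{q-1}\bigr).$$
For $q=\infty$ no condition is imposed.

**(b)** Let $V$ be a discrete valuation ring, faithfully flat over $O$, with finite residue field. A *test scheme over $V$* is a flat regular $V$-scheme whose special fibre is regular. An *integral canonical model over $V$* is a separated smooth integral model $\mathcal N'$ of $(\mathrm{Sh}(G,\mathcal X)/H)_{V[1/p]}$, in the sense of [Va3, Def. 1.3.1 (a)], such that every $V$-morphism $Y_{\mathbb Q}\to\mathcal N'$ with $Y$ a test scheme extends to $Y$.

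**1.4. Basic Theorem.** *Let $Y$ be a flat regular $O$-scheme. Assume that its local rings of residue characteristic $p$ and dimension at least $2$ are $q$-moderate. Then every $O$-morphism $Y_{\mathbb Q}\to\mathcal N$ extends uniquely to $Y$.*

**1.5. Main Theorem A.** *Let $V$ be as in 1.3 (b), of absolute ramification index $e$. The following are equivalent:*

**(a)** *$e<q$;*

**(b)** *$\mathcal N_V$ is an integral canonical model over $V$;*

**(c)** *an integral canonical model over $V$ exists.*

*If $G^{\rm ad}$ has $\mathbb Q$-rank $0$, they are also equivalent to:*

**(d)** *$\mathcal N_{K,V}$ is the Néron model of its generic fibre.*

**1.6. Main Theorem B.** *The following are equivalent:*

**(a)** *$q=\infty$;*

**(b)** *for every flat regular $O$-scheme $Y$, every $O$-morphism $Y_{\mathbb Q}\to\mathcal N$ extends to $Y$;*

**(c)** *the geometric special fibre of $\mathcal N_K$ contains no rational curve.*

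For finite $q$ we do not claim that every ring which is not $q$-moderate obstructs extension into the given $\mathcal N$. Sharpness is proved in the sense of Theorem 1.5.

**1.7. Earlier results related to Theorems 1.4 to 1.6.**

**(i)** Milne [Mi, Sect. 2] conjectured that a smooth model with the property 1.6 (b) always exists. An example of Raynaud and Gabber [dJO, Sect. 6] led to smaller classes of test schemes; see [Mo, Sect. 3].

**(ii)** With such smaller classes, existence over $O$ is due to Vasiu [Va1,3], Kisin [Ki1], and Kim–Madapusi Pera [KM]. Bakker–Shankar–Tsimerman [BST] treat all Shimura varieties for large $p$. Madapusi–Youcis [MY] treat the preabelian type for $p>2$. They also prove a mapping property for normal schemes, in which an extension of the $p$-adic realization is part of the given data.

**(iii)** Vasiu–Zink [VZ] obtain the extension property and Néron models for $e\le p-1$. This is also the bound in [GV] and [Ga]. They show that $V[[y]]$ is not healthy for complete $V$ with $e\ge p$ [VZ, Thm. 28], but this does not decide the question for a given Shimura variety. To my knowledge the range $p\le e<q$, the non-existence for $e\geq q$ for every triple, and the classification 1.6 are new.

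**(iv)** Several ideas below have earlier sources. The comparison of lengths under Frobenius is due to Vasiu–Zink in dimension $2$. Guo [Gu, Cor. F] gives a prismatic criterion for extending $p$-divisible groups. Dividing by a subgroup that degenerates at the closed point is the idea of Raynaud and Gabber. Distances between non-compact places occur in [TX] for quaternionic Shimura varieties. Positivity of automorphic bundles on unitary special fibres is studied in [Ya].

**1.8. On the proofs.** A morphism that fails to extend produces a rational curve in the special fibre. The $p$-divisible group along this curve decomposes according to the orbits $\mathfrak o$. If $r(\mathfrak o)\ge2$, the compact factors allow us to replace Frobenius by its $n(\mathfrak o)$-th power in a length estimate, and the corresponding summand is constant. If $r(\mathfrak o)\le1$, a computation of degrees shows that the summand provides no tangent direction for the curve. This gives Theorem 1.4.

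For $e\ge q$ we construct a point of $\mathcal N$ from commuting root subgroups. A Hecke translate at $p$ of its generic fibre does not extend.

## 2. Preliminaries

Subsections 2.1 to 2.3 reduce the problem to complete local rings and to convenient abelian schemes. Subsection 2.4 states the Dieudonné theory that we use.

**2.1. Notations.** Let $\mathbb F:=\overline{\mathbb F}_p$. The embedding of 1.2 gives $O\to W(\mathbb F)$, and likewise for the other triples that occur. We write $\ell$ for length and $U$ for the punctured spectrum of a local ring $R$.

Let $R$ be a regular local $O$-algebra of mixed characteristic $(0,p)$ and dimension at least $2$. We say that $\mathcal N$ is *pure at $R$* if every $O$-morphism $U\to\mathcal N_K$ extends to $\operatorname{Spec}R$, for all $K$. We call $R$ *strict* if it is a complete $W(\mathbb F)$-algebra with algebraically closed residue field.

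Every $R$ has a faithfully flat strict extension $R'$ with the same regular systems of parameters. Purity at $R'$ implies purity at $R$, since the schematic closure of a graph commutes with flat base change.

**2.2. Lemma.** *Let $R$ be strict, with residue field $k$.*

**(a)** *Every morphism $U\to\mathcal N_K$ lifts to $\mathcal N$, and it extends to $R$ if and only if its lift does.*

**(b)** *The model $\mathcal N$ is pure at $R$ if and only if the models of all simple factors of the adjoint triple are. The same holds for the absence of rational curves in $\mathcal N_{K,k}$.*

**(c)** *Given $f:U\to\mathcal N_K$, let $Z$ be the normalization of the closure of its graph in $\mathcal N_{K,R}$. If $f$ does not extend, there is a morphism $\mathbb P^1_k\to Z_k$ that is non-constant as a morphism to $\mathcal N_{K,k}$.*

*Proof:* The schemes $\operatorname{Spec}R$, $U$ and $\mathbb P^1_k$ are simply connected, the second by the purity of the branch locus. This gives (a). It also gives (b), by 1.1 (iii) and because $G^{\rm ad}(\mathbb A_f^{(p)})$ permutes transitively the connected components of $\mathcal N^{\rm ad}_{W(\mathbb F)}$ [Va1, Lem. 3.3.2].

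For (c), take the closure of the graph in a projective compactification of $\mathcal N_{K,R}$. Each of its points of characteristic $p$ is the centre of a discrete valuation ring of $\operatorname{Frac}R$. By (a) and 1.1 (ii), this point lies in $\mathcal N_{K,R}$. Hence $Z$ is proper over $R$, and it is an isomorphism over $U$.

A rational section of a proper scheme over a regular noetherian integral base extends if no geometric fibre contains a rational curve [GLL, Prop. 6.2]. As $Z_k$ is finite over $\mathcal N_{K,k}$, (c) follows. $\square$

**2.3. Lemma.** *Consider a simple adjoint triple of abelian type with group $\operatorname{Res}_{F/\mathbb Q}J$, where $J$ is absolutely simple. It is the adjoint of a triple $(G,\mathcal X,H)$ of Hodge type for which the following holds. There are a CM quadratic extension $L$ of $F$ unramified above $p$ and, up to prime-to-$p$ isogeny, an abelian scheme $\mathcal A$ over $\mathcal N_K$ with an action of $O_L$, such that:*

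**(i)** *if $\tau:L\to W(\mathbb F)[1/p]$ lies over a compact factor, the Hodge filtration of $H^1_{\rm dR}(\mathcal A)_\tau$ is zero or everything;*

**(ii)** *the Hodge line bundle of $\mathcal A$ is ample on the special fibre;*

**(iii)** *if $J$ has type $A_{m-1}$, then $\mathcal N_K$ is open and closed in the moduli scheme [Ko, Sect. 5] of a PEL datum unramified at $p$, given by a free module of rank one over a central simple $L$-algebra $B$ of degree $m$, and $\mathcal A$ is universal.*

*Proof:* In type $A$ this is the standard construction, cf. [Va2, Prop. 3.2]. Write $J$ as the projective unitary group of a central simple $L$-algebra $C$ with an involution $*$ of the second kind. For $m=2$ we choose any $L$ unramified above $p$. Let $B:=C^{\rm op}$ act on $C$, and use the form $\operatorname{Tr}(a\xi b^*)$. Here $\xi=-\xi^*$ is chosen by weak approximation to be a unit at $p$ and to define a polarization.

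In the other types we use the proof of [De, Prop. 2.3.10], with $L$ unramified above $p$ as in [Va3, Subsect. 2.2]. It gives a group $G$ unramified at $p$ and a symplectic representation with a commuting action of $L$. Each $\tau$-eigenspace over a compact factor has a single Hodge type. By Zarhin's trick, after taking a multiple of the representation, $H$ fixes a self-dual lattice. By 1.1 (iii) the resulting abelian scheme $\mathcal A_0$ has ample Hodge line bundle.

The $O_L$-span of the lattice defines an abelian scheme $\mathcal A$ on the generic fibre, isogenous to $\mathcal A_0$. It extends to $\mathcal N_K$ because $\mathcal N_K$ is healthy, and its endomorphisms extend by [FC, Ch. I, Prop. 2.7]. The Hodge line bundles of $\mathcal A$ and $\mathcal A_0$ differ by a combination of connected components of the smooth special fibre. They are therefore isomorphic on that fibre. $\square$

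In this situation $\mathcal A[p^\infty]=\prod_wD_w$, where $w$ runs through the primes of $L$ above $p$. The prime of $F$ below $w$ determines an orbit $\mathfrak o_w$ in $I=\operatorname{Hom}(F,\overline{\mathbb Q})$.

**2.4. Breuil–Kisin modules.** Let $k$ be a perfect field of characteristic $p$. Let $S:=W(k)[[x_1,\ldots,x_d]]$, with the Frobenius lift $\varphi(x_j)=x_j^p$. Let $E=p-h$, where $h\in(x_1,\ldots,x_d)$ is non-zero modulo $p$, and put $R:=S/(E)$. Every strict ring has such a presentation for each regular system of parameters.

A *Breuil–Kisin module* is a finite $S$-module $M$ with maps $\Phi:\varphi^*M\to M$ and $\Psi:M\to\varphi^*M$ whose two composites are $E$. We use the following results, all valid for $p=2$.

**(a)** [AL, Sect. 4]. A $p$-divisible group $D$ over a quasi-syntomic ring has a contravariant prismatic Dieudonné crystal $\mathcal M(D)$, compatible with base change. Regular $p$-complete rings and perfectoid rings are quasi-syntomic. The crystal is locally free, and the cokernel of its linearized Frobenius is killed by the prismatic ideal $\mathcal I$. Over a perfect field it is the classical Dieudonné module, up to a Frobenius twist. Over a perfectoid ring $P$ it gives an anti-equivalence with the finite projective Frobenius modules over $A_{\inf}(P)$ for which this cokernel is projective over $P$.

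**(b)** [BS, Cor. 3.8]. Let $P$ be $p$-complete and without $p$-torsion. Lisse $\mathbb Z_p$-sheaves on $\operatorname{Spec}P[1/p]$ are equivalent, functorially in $P$, to $F$-crystals over $\mathcal O_\Delta[1/\mathcal I]^\wedge_p$.

In the situation of (a), the crystal $\mathcal M(D)[1/\mathcal I]^\wedge_p$ corresponds to the dual of $T_pD$. We recall why. Over perfectoid rings, applying $\mathcal M$ to homomorphisms $\mathbb Q_p/\mathbb Z_p\to D$ gives a natural pairing of the two local systems. Its perfectness can be checked over $O_C$, with $C$ complete and algebraically closed. By (a) it then amounts to the following statement: a row vector $f$ over $W(C^\flat)$ with $\varphi(f)=fa$, where $a$ is a matrix over $W(O_{C^\flat})$, has entries in $W(O_{C^\flat})$. This follows modulo successive powers of $p$ by looking at an entry of largest absolute value.

**(c)** [La, Sects. 6 and 7], composed with Cartier duality. Free Breuil–Kisin modules are anti-equivalent to $p$-divisible groups over $R$. Those killed by a power of $p$ and of projective dimension at most $1$ are anti-equivalent to finite flat commutative group schemes of $p$-power order; the order is $p^{\ell(M_{(p)})}$. Kernels of isogenies correspond to cokernels. These functors commute with extensions of $k$ and with substitutions of variables compatible with $\varphi$. The Dieudonné module of the closed fibre is $\sigma^*(M/(x_1,\ldots,x_d)M)$.

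## 3. The proof of Theorem 1.4

Proposition 3.2 treats the orbits with $r(\mathfrak o)\ge2$, and Proposition 3.3 treats the others. They are combined in Subsection 3.4.

**3.1. Lemma.** *Let $A:=k[[x_1,\ldots,x_d]]$ with $k$ perfect, and let $h\in A$ lie outside the ideal $(x_1^{p^n},\ldots,x_d^{p^n},(x_1\cdots x_d)^{p^n-1})$. Let $C_i$, $i\in\mathbb Z/r$, be $A$-modules of finite length, with maps $\Phi_i:\varphi^*C_{i-1}\to C_i$ and $\Psi_i:C_i\to\varphi^*C_{i-1}$ such that $\Psi_i\Phi_i=h$. Let $\mathcal J\subset\mathbb Z$ be the set of indices at which neither map is an isomorphism. If distinct elements of $\mathcal J$ differ by at least $n$, then all $C_i$ vanish.*

*Proof:* The Frobenius of $A$ is flat, and $\varphi^*$ multiplies lengths by $p^d$. This settles the case $\mathcal J=\emptyset$.

Let $a\ge n$. The element $h$ is not in the socle of $\varphi^{a*}k=A/(x_1^{p^a},\ldots,x_d^{p^a})$, so $\ell(h\varphi^{a*}k)\ge2$. For each exact sequence $0\to N'\to N\to N''\to0$ we have $\ell(hN)\ge\ell(hN')+\ell(hN'')$. A composition series therefore gives $\ell(h\varphi^{a*}C)\ge2\ell(C)$ for every $C$ of finite length.

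If $i<i'$ are consecutive in $\mathcal J$, then $\varphi^*C_{i'-1}\simeq\varphi^{(i'-i)*}C_i$. Multiplication by $h$ on this module factors through $C_{i'}$. Thus $\ell(C_{i'})\ge2\ell(C_i)$, and periodicity gives the result. $\square$

Let $R$ be strict, and let $D$ be a $p$-divisible group over $U$ of height $rm$ with an action of $W(\mathbb F_{p^r})$. Index the embeddings $W(\mathbb F_{p^r})\to W(\mathbb F)$ by $\mathbb Z/r$, so that $\sigma$ adds $1$. Call $i\in\mathbb Z$ *definite* if $\operatorname{Lie}(D)_i$ has rank $0$ or $m$.

**3.2. Proposition.** *Assume that $R$ is $p^n$-moderate and that distinct non-definite indices differ by at least $n$. Then $D$ extends to $R$.*

*Proof:* Write $R=S/(E)$ as in 2.4, using parameters as in 1.3 (a), and put $A:=S/pS$. The image of $h$ in $A$ satisfies the hypothesis of Lemma 3.1. Otherwise $h-pc$ would lie in the ideal of 1.3 (a) for some $c\in(x_1,\ldots,x_d)$, and its image in $R$ is $p$ times a unit.

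*Step 1: a vector bundle.* Let $S_j$ be the $(p,E)$-adic completion of $S[1/x_j]$. The ring $S_j/(E)$ is the $p$-adic completion of $R[1/x_j]$. Evaluating 2.4 (a) on the prism $(S_j,(E))$ gives a projective $S_j$-module $M_j$ with maps $\Phi,\Psi$. These modules agree over the completions of the rings $S[1/x_jx_{j'}]$.

Applying 2.4 (b) to the dual of $T_pD$ over $R[1/p]$ gives a projective module $M_\eta$ over $S[1/E]^\wedge_p$ with bijective $\Phi$. It is compatibly identified with $M_j$ over $S_j[1/E]_p^\wedge$.

For each $s\geq1$, Beauville–Laszlo gluing along $E$ now gives a vector bundle $\mathcal M_s$ on the punctured spectrum of $S/p^s$. It carries maps $\Phi,\Psi$ and an action of $W(\mathbb F_{p^r})$, and $\mathcal M_{s+1}/p^s=\mathcal M_s$.

Decompose it according to the indices $i\in\mathbb Z/r$. After a uniform shift of indices, one of $\Phi_i,\Psi_i$ is an isomorphism whenever $i$ is definite. Indeed, this can be checked at geometric points of $S_j/(p,E)$, where it is a property of classical Dieudonné modules.

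*Step 2: the bundle is free.* Let $\mathcal U$ be the punctured spectrum of $A$. Consider the $A$-modules
$$H^j(\mathcal U,\mathcal M_1)\quad(1\le j\le d-2),\qquad \operatorname{Coker}\bigl(H^0(\mathcal U,\mathcal M_s)\to H^0(\mathcal U,\mathcal M_1)\bigr)\quad(s\ge1).$$
The former have finite length by local duality. The latter are finitely generated and vanish after inverting any $x_j$, so they have finite length too. As $\varphi$ is flat, all of them inherit maps $\Phi_i,\Psi_i$ with composite $-h$, one of which is an isomorphism for each definite $i$. By Lemma 3.1 they vanish.

Hence $H^0(\mathcal U,\mathcal M_1)$ has depth $d$ and is free. A basis of it lifts to each $\mathcal M_s$ and trivializes it. Therefore
$$M:=\varprojlim_sH^0(\mathcal U,\mathcal M_s)$$
is a free Breuil–Kisin module that induces $M_\eta$ and the $M_j$. The cokernel of its $\Phi$ is free over $R$ by the Auslander–Buchsbaum formula.

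*Step 3: descent.* Let $S_\infty$ be the completed perfection of $S$. The ring $R_\infty:=S_\infty/(E)$ is perfectoid and faithfully flat over $R$. By 2.4 (a), the module $M\otimes_SS_\infty$ defines a $p$-divisible group $D'$ over $R_\infty$.

By full faithfulness, $D'$ is identified with $D$ over the $p$-adic completion of each $R_\infty[1/x_j]$. By 2.4 (b), it is compatibly identified with $D$ over $R_\infty[1/p]$. Gluing gives $D'\simeq D$ over $U\times_RR_\infty$. By flat base change,
$$H^0(U,\mathcal O_{D[p^s]})\otimes_RR_\infty=\mathcal O(D'[p^s]).$$
Thus $H^0(U,\mathcal O_{D[p^s]})$ is finite and free over $R$. The group laws and the transition maps extend from $U$, as $R$ has depth at least $2$. The resulting system is a $p$-divisible group because it is one over $R_\infty$ (cf. [GV, Lem. 3]). $\square$

**3.3. Proposition.** *In the situation of Lemma 2.3, let $f:\mathbb P^1_k\to\mathcal N_{K,k}$ be a morphism, with $k\supset\mathbb F$ algebraically closed. If $f^*D_w$ is constant whenever $r(\mathfrak o_w)\ge2$, then $f$ is constant.*

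*Proof:* Let $\mathcal H_\tau$ be the $\tau$-part of $f^*H^1_{\rm dR}(\mathcal A)$. The Hodge and conjugate filtrations give exact sequences
$$0\to\mathcal F_\tau\to\mathcal H_\tau\to\mathcal Q_\tau\to0,\qquad 0\to{\rm Fr}^*\mathcal Q_\tau\to\mathcal H_{\sigma\tau}\to{\rm Fr}^*\mathcal F_\tau\to0.\tag{1}$$
Hence $\deg\mathcal H_{\sigma\tau}=p\deg\mathcal H_\tau$, so all $\mathcal H_\tau$ have degree $0$.

If $J$ is not of type $A$, every non-compact factor has real rank at least $2$. By the hypothesis and 2.3 (i), all $\mathcal F_\tau$ then have degree $0$. So $f$ is constant by 2.3 (ii).

Let $J$ have type $A_{m-1}$. Apply to (1) an idempotent of $O_B\otimes\mathbb Z_p$ that has rank one in each matrix factor, and keep the same notation. Now $\mathcal H_\tau$ has rank $m$, and the ranks of $\mathcal F_\tau,\mathcal Q_\tau$ form the signature at $\tau$. The polarization gives
$$\mathcal H_{\bar\tau}\simeq\mathcal H_\tau^\vee,\qquad \mathcal F_{\bar\tau}\simeq\mathcal Q_\tau^\vee,\qquad \mathcal Q_{\bar\tau}\simeq\mathcal F_\tau^\vee.$$
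By deformation theory, the pull-back of the tangent bundle embeds in $\bigoplus_\tau\mathcal F_\tau^\vee\otimes\mathcal Q_\tau$. We claim that this sum has no line subbundle of positive degree. The terms with $r(\mathfrak o)=0$ vanish, and those with $r(\mathfrak o)\ge2$ are trivial bundles.

Let $r(\mathfrak o)=1$, and put $c:=|\mathfrak o|$. Only one pair $\tau,\bar\tau$ contributes, and its two terms are isomorphic. Choose $\tau$ so that $\mathcal F_\tau$ is a line bundle, say of degree $a$. We have $\sigma^c\tau\in\{\tau,\bar\tau\}$, and the intermediate embeddings lie over compact factors. So (1) gives an embedding of ${\rm Fr}^{c*}\mathcal Q_\tau$ in $\mathcal H_\tau$ or in $\mathcal H_\tau^\vee$.

For a bundle $\bigoplus\mathcal O(a_j)$ put $\deg^+:=\sum\max(a_j,0)$; it is the largest degree of a subsheaf. As $\deg\mathcal H_\tau=0$, we have $\deg^+\mathcal H_\tau^\vee=\deg^+\mathcal H_\tau$. Therefore
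$$p^c\deg^+\mathcal Q_\tau\le\deg^+\mathcal H_\tau\le\max(a,0)+\deg^+\mathcal Q_\tau .$$
It follows that $-a=\deg\mathcal Q_\tau\le\deg^+\mathcal Q_\tau\le\max(a,0)$. Thus $a\ge0$, and every line summand of $\mathcal Q_\tau$ has degree at most $a$. This proves the claim.

A non-constant $f$ is the composite of some power ${\rm Fr}^b$ of the Frobenius of $\mathbb P^1_k$ and a morphism with non-zero differential. It would give a non-zero map from $\mathcal O(2p^b)$ to the pull-back of the tangent bundle, contrary to the claim. $\square$

**3.4. End of the proof of Theorem 1.4.** We first show that *$\mathcal N$ is pure at every $q$-moderate ring $R$*. By 2.1 and Lemma 2.2 (b), we can assume that $R$ is strict and that we are in the situation of Lemma 2.3.

Let $U\to\mathcal N_K$ be given, and let $Z$ be as in Lemma 2.2 (c). Suppose that $r(\mathfrak o_w)\ge2$. By 2.3 (i), distinct non-definite indices of $D_w$ differ by at least $n(\mathfrak o_w)$. As $p^{n(\mathfrak o_w)}\ge q$, Proposition 3.2 extends $D_w$ from $U$ to $R$.

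By Tate's theorem on homomorphisms over a normal base, the pull-back of this extension to $Z$ is isomorphic to the pull-back of $D_w$ from $\mathcal N_K$. So $D_w$ is constant on $Z_k$. Proposition 3.3 and Lemma 2.2 (c) show that $U\to\mathcal N_K$ extends.

Now let $Y_{\mathbb Q}\to\mathcal N$ be as in the theorem. As $\mathcal N_K$ is separated and of finite presentation, extensions over local rings of $Y$ are unique, spread out, and glue. They exist in dimension $1$ by 1.1 (ii). They exist in every dimension by purity and induction. Passing to the limit over $K$ completes the proof. $\square$

## 4. The proof of the Main Theorem A

Subsections 4.2 to 4.6 prove the following proposition. Subsection 4.7 deduces the theorem. Let $\breve V$ be the completion of a strict henselization of $V$.

**4.1. Proposition.** *If $e\ge q$, then $\mathcal N$ is not pure at $\breve V[[y]]$.*

**4.2. The Hodge type setting.** Choose an orbit $\mathfrak o$ with $r(\mathfrak o)\ge2$ and $q=p^n$, where $n=n(\mathfrak o)$. By Lemma 2.2 (b) and [Va3, Prop. 1.4], we can assume that the triple is of Hodge type, and that $G_{\mathbb Z_p}$ is a closed reductive subgroup of the similitude group of a self-dual lattice.

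Let $\Lambda$ be the dual $\mathbb Z_p$-lattice. Let $(s_\alpha)$ be tensors that define $G_{\mathbb Z_p}\subset{\rm GL}_\Lambda$, and let $\mathcal A$ now be the pull-back of the universal abelian scheme. Let $\mu$ be an inverse Hodge cocharacter over $W(\mathbb F)$; it has weights $0$ and $1$ on $\Lambda$. We use three known facts.

**(a)** Some $z_0\in\mathcal N(\mathbb F)$ has Dieudonné module with tensors isomorphic to $(\Lambda_{W(\mathbb F)},\sigma(\mu(p))\sigma,(s_\alpha))$. This is the non-emptiness of central leaves. See [KMS, Thm. 1] and [Ki2, Prop. 1.4.4], or, for all $p$, the surjectivity theorem in [MY, Subsect. 1.4].

**(b)** Let $d=1$ in 2.4 (c), with $k$ finite or algebraically closed. The module $M$ of $D$ is the image of $(T_pD)^\vee$ under Kisin's fully faithful tensor functor, compatibly with the crystalline comparison. If Frobenius-invariant tensors of $M$ define a reductive group, then $M$ and $(T_pD)^\vee\otimes S$ are isomorphic as modules with tensors [KM, Thm. 1.5, Rm. 1.6 and Thm. 1.12].

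**(c)** At a point with values in a finite field $k$, the complete local ring of $\mathcal N_{K,W(k)}$ is a quotient of the universal deformation ring of the $p$-divisible group. A deformation over a $p$-adic ring of integers factors through this quotient if it is *$G$-adapted*. This means that the crystalline tensors lift to Frobenius-invariant tensors of $\varphi^*M$, that this module with tensors is constant, and that the Hodge filtration is split by a cocharacter of $G$ lifting a fixed splitting on the closed fibre [KM, Def. 2.3, Prop. 2.4 and Sect. 3].

**4.3. Lemma.** *We can choose $\mu$, a maximal torus $T\subset G_{\mathbb Z_p}$ through which it factors, and a Frobenius orbit of pairwise orthogonal long roots $\alpha_j=\sigma^j\alpha_0$, $j\in\mathbb Z/l$, such that $l>n$ and*
$$\langle\alpha_0,\mu\rangle=-1,\qquad\langle\alpha_j,\mu\rangle=0\quad(0<j<n),\qquad\langle\alpha_n,\mu\rangle=1.\tag{2}$$

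*Proof:* Start with a Borel pair over $\mathbb Z_p$ and with $\mu$ dominant. It suffices to obtain (2) with $+1$ in place of $-1$, since we can then reflect $\mu$ in $\alpha_0$. Choose $i\in\mathfrak o$ such that $i$ and $\sigma^ni$ are non-compact. The factors strictly between them are compact.

If $\mathfrak o$ has at least two non-compact factors, then $n<|\mathfrak o|$. We take for $\alpha_0$ the highest root of the factor $i$.

Otherwise $n=|\mathfrak o|$ and $r_i\ge2$, and $\sigma^n$ acts on the factor $i$ by a diagram automorphism $\delta$. We give orthogonal long roots $\alpha,\beta$ of this factor, both pairing to $1$ with $\mu$, and an element $w$ of its Weyl group that exchanges them. The coordinates are the usual ones.

| Type | $\alpha$ | $\beta$ | $w$ |
|---|---|---|---|
| $A_{m-1}$ | $e_1-e_m$ | $e_2-e_{m-1}$ | $(1\;2)(m-1\;\,m)$ |
| $B_m$ | $e_1+e_2$ | $e_1-e_2$ | sign change of $e_2$ |
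| $C_m$ | $2e_1$ | $2e_2$ | $(1\;2)$ |
| $D_m$, $\mu^{\rm ad}=e_1$ | $e_1+e_2$ | $e_1-e_2$ | sign change of $e_2,e_m$ |
| $D_m$, $m\ge5$, other $\mu$ | $e_1+e_2$ | $e_3+e_4$ | $(1\;3)(2\;4)$ |

In type $D_4$ we choose the coordinates so that $\mu^{\rm ad}=e_1$. Outside type $D_4$, $\delta$ fixes $\alpha$ and $\beta$. In type $D_4$, $\delta$ fixes $\alpha$, and both $\delta$ and $w$ permute the four orthogonal roots $e_1\pm e_2$, $e_3\pm e_4$.

In all cases $(w\sigma)^n\alpha=w\delta\alpha=\beta$, and the $w\sigma$-orbit of $\alpha$ consists of pairwise orthogonal long roots. By Lang's theorem there is a maximal torus of $G_{\mathbb Z_p}$ on whose root datum Frobenius acts as $w\sigma$. We transport $\mu$ and $\alpha_0:=\alpha$ to it. $\square$

Choose root homomorphisms $u_j:\mathbb G_a\to G$ for the $\alpha_j$, defined over $W(\mathbb F_{p^l})$, with $\sigma(u_j)=u_{j+1}$. They commute with one another. The cocharacter $\lambda:=\sum_j\alpha_j^\vee$ is defined over $\mathbb Z_p$, and $\langle\alpha_j,\lambda\rangle=2$. Fix an integer $N$ larger than all differences of weights of $\lambda$ on $\Lambda$.

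**4.4. A point of $\mathcal N$.** Let $k$ be a large finite field, containing the residue field of $V$, over which the image of $z_0$ in $\mathcal N_K$ and all the data above are defined. Approximate the isomorphism of 4.2 (a) modulo $p^{N+1}$, enlarging $k$ if necessary. The Dieudonné module over $k$ then becomes
$$(\Lambda_{W(k)},\ \sigma(g_0\mu(p))\sigma),\qquad g_0\in G(W(k)),\quad g_0\equiv1\bmod p^N.$$

Let $V'$ be the unramified extension of the completion of $V$ with residue field $k$. Multiplying an Eisenstein polynomial by a unit, write $V'=W(k)[[x]]/(E)$ with $E=p-h$ and $h\in x^eW(k)[[x]]$. Put $S:=W(k)[[x,y]]$ and $t:=y/x$. As $e\ge q$, both $ht$ and $ht^q$ lie in $yS$. Define a free Breuil–Kisin module by
$$M:=\Lambda\otimes S,\qquad\Phi:=g_0\,u_n(pht^q)\,\mu(E)\,u_0(-pht).\tag{3}$$
Modulo $(x,y)$ we have $\Phi=g_0\mu(p)$. So $M$ defines a deformation $D$ of $\mathcal A_{z_0}[p^\infty]$ over $V'[[y]]$.

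For $a\ge1$, a subscript $a$ will denote the specialization $y\mapsto x^a$, which commutes with $\varphi$. The constant tensors $s_\alpha$ of $M_a$ are Frobenius-invariant. The Hodge filtration of $D_a$ is split by the conjugate of $\mu$ under $u_0(pht)_a$, and this element is the identity on the closed fibre. Thus $D_a$ is $G$-adapted.

The ideals $(y-x^a)$ of $V'[[y]]$ have intersection zero. By 4.2 (c), $D$ therefore comes from a point of $\mathcal N_K(V'[[y]])$.

From now on we extend $k$ to $\mathbb F$ and put $R:=\breve V[[y]]$. We obtain $z\in\mathcal N(R)$ with $\mathcal A_z[p^\infty]=D$.

**4.5. A subgroup of the generic fibre.** Put
$$g:=\prod_{j=0}^{n-1}u_j(pt^{p^j}),\qquad\gamma:=p^sg\lambda(p),$$
where $s$ is so large that $\gamma$ has entries in $S[t]$. As $G$ contains the homotheties, $\gamma\in G(S[t][1/p])$.

We have $\varphi(g)=\prod_{j=1}^nu_j(pt^{p^j})$. By (2), the $u_j$ with $0<j<n$ commute with $\mu(E)$, while
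$$\mu(E)u_n(c)=u_n(Ec)\mu(E),\qquad u_0(c)\mu(E)=\mu(E)u_0(Ec).$$
Since $h+E=p$, it follows that
$$g^{-1}u_n(pht^q)\mu(E)u_0(-pht)\varphi(g)=u_n(p^2t^q)\mu(E)u_0(-p^2t).$$
Conjugating by $\lambda(p)$ gives
$$\gamma^{-1}\Phi\varphi(\gamma)=(\gamma^{-1}g_0\gamma)\,u_n(t^q)\,\mu(E)\,u_0(-t).\tag{4}$$
The first factor lies in $G(S[t])$ by the choice of $N$.

Consequently $\gamma M[1/x]$ is stable under $\Phi$ and $\Psi$. Likewise each $\gamma_aM_a\subset M_a$ is a free Breuil–Kisin submodule. It defines an isogeny $D_a\to D'_a$ over $\breve V$, whose kernel we denote by $B'_a$.

*We claim that there is a finite étale subgroup $B_\eta$ of $D$ over $R[1/p]$ which specializes to the generic fibre of every $B'_a$.*

The $S[1/x]$-module $M[1/x]/\gamma M[1/x]$ is killed by a power of $p$ and has projective dimension $1$. So its only associated prime is $(p)$. The same is then true of the image $Q^0$ of $M$ in it.

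Let $Q$ be the module of sections of $Q^0$ over the punctured spectrum of $S$. As $S/pS$ has dimension $2$, the module $Q$ is finite and has depth $2$. Hence it has projective dimension $1$. As $\varphi$ is flat, $Q$ inherits $\Phi$ and $\Psi$. By 2.4 (c), the map $M\to Q$ defines a homomorphism $B\to D$ with $B$ finite and flat over $R$. Let $B_\eta$ be its image over $R[1/p]$.

The sequence $y-x^a,x$ is $Q$-regular, so $Q_a$ has no $x$-torsion. Thus $M_a\to Q_a$ induces a map $M_a/\gamma_aM_a\to Q_a$, which is an isomorphism after inverting $x$. This gives a homomorphism $B_a\to B'_a$ between groups of the same order.

Its generic fibre is surjective. Otherwise it would factor through a flat subgroup of smaller order, and the map of modules could not be an isomorphism at the prime $(p)$. The claim follows.

**4.6. The Hecke translate.** Under 4.2 (b), the étale tensors of $z_1$ correspond to the constant tensors $s_\alpha$ of $M_1$. Indeed, both give Frobenius-invariant lifts of the crystalline tensors of $z_0$, and such lifts are unique.

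The element $\gamma_1$ fixes the $s_\alpha$. Hence $(\gamma_1M_1,(s_\alpha))$ is isomorphic to $(M_1,(s_\alpha))$ as a module with tensors. By 4.2 (b) and Lang's theorem, the lattices $T_pD_1$ and $T_pD'_1$ lie in the same $G(\mathbb Q_p)$-orbit, say $T_pD'_1=g_pT_pD_1$.

The existence of $B_\eta$ means that $\pi_1(\operatorname{Spec}R[1/p])$ stabilizes both lattices. So the generic fibre of $z$ lifts to level $H\cap g_pHg_p^{-1}$. Applying the Hecke operator $g_p$, we get
$$z':\operatorname{Spec}R[1/p]\to\mathrm{Sh}(G,\mathcal X)/H,\qquad\mathcal A_{z'}=\mathcal A_z/B_\eta .$$
By 1.1 (ii), $z'$ extends to $U$.

Suppose that it extends to $R$. Then the isogeny $\mathcal A_z\to\mathcal A_{z'}$ extends to $R$ [FC, Ch. I, Prop. 2.7], and its kernel is finite and flat. By 4.5 this kernel specializes to each $B'_a$. In particular $B'_1$ and $B'_2$ have the same closed fibre in $D_{\mathbb F}$.

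Thus the reductions of $\gamma_1$ and $\gamma_2$ modulo $x$ define the same lattice in $\Lambda_{W(\mathbb F)}$. These reductions are obtained from $\gamma$ by putting $t=1$ and $t=0$. Therefore
$$\lambda(p)^{-1}\prod_{j=0}^{n-1}u_j(p)\,\lambda(p)=\prod_{j=0}^{n-1}u_j(1/p)$$
lies in $G(W(\mathbb F))$. This is false, so Proposition 4.1 is proved. $\square$

**4.7. End of the proof of Theorem 1.5.** In a local ring of residue characteristic $p$ of a test scheme over $V$, the element $p$ is a unit times $x_1^e$, where $x_1$ is a regular parameter. If $e<q$ and the dimension is at least $2$, this ring is $q$-moderate. So (a) implies (b) by Theorem 1.4. As $\breve V[[y]]$ is a test scheme, Proposition 4.1 and Lemma 2.2 (a) show that (b) implies (a). Clearly (b) implies (c).

Assume (c), and let $\mathcal N'$ be an integral canonical model over $V$. As $\mathcal N_V$ is a test scheme, the identity of the generic fibre extends to an equivariant morphism $\mathcal N_V\to\mathcal N'$. Let $\rho:\mathcal N_{K,V}\to\mathcal N'/K$ be the induced morphism.

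A point of $\mathcal N'/K$ with values in a strictly henselian discrete valuation ring of mixed characteristic lifts to $\mathcal N'$. By 1.1 (ii) it then lifts to $\mathcal N_V$. As in the proof of Lemma 2.2 (c), $\rho$ is proper. Being birational, it has connected fibres and is an isomorphism over the points of codimension $1$.

The preimage of a connected component of the special fibre is connected, and hence irreducible by smoothness. So $\rho$ contracts no divisor, and its Jacobian determinant is invertible. Thus $\rho$ is an isomorphism, and (b) holds.

Finally let $G^{\rm ad}$ have $\mathbb Q$-rank $0$, and let $Y$ be smooth over $V$. A morphism $Y_{\mathbb Q}\to\mathcal N_K$ extends in codimension $1$ by projectivity. If $e<q$, it extends to $Y$ by the purity statement of 3.4. So (a) implies (d).

If $e\ge q$, Proposition 4.1 gives a morphism $\operatorname{Spec}\breve V[[y]][1/p]\to\mathcal N_K$ that does not extend. By Popescu's theorem, $\breve V[[y]]$ is a filtered colimit of smooth $V$-algebras. The morphism comes from the generic fibre of one of them, and it cannot extend to that algebra. So (d) fails. $\square$

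## 5. The proof of the Main Theorem B

Assume that $q=\infty$. Then (b) is Theorem 1.4. To prove (c), by Lemma 2.2 (b) we can place ourselves in the situation of Lemma 2.3. No orbit has $r(\mathfrak o)\ge2$, so Proposition 3.3 shows that every morphism $\mathbb P^1_{\mathbb F}\to\mathcal N_{K,\mathbb F}$ is constant.

Assume that $q<\infty$, and take $V:=O[p^{1/q}]$. By Proposition 4.1 and Lemma 2.2 (a), statement (b) fails for $Y=\operatorname{Spec}\breve V[[y]]$. By Lemma 2.2 (c), the fibre $\mathcal N_{K,\mathbb F}$ contains a rational curve, so (c) fails as well. $\square$
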